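# On the Distance between Unitary Orbits of Matrix Families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how closely one family of $d\times d$ matrices can be matched to another by a common unitary change of basis. We give a deterministic polynomial-time procedure that approximates this distance within a factor $O(d^3\sqrt{\log d})$ and returns a unitary matrix attaining the bound. The factor does not depend on the number of matrices, their norms, or any eigen-gap. The result covers simultaneous conjugation, the left–right action and all quiver representations. It extends to orthogonal groups at the cost of a further factor $d$. The procedure treats alignment as a segmentation of the direct sum of the two families, and alternates a normalisation with the eigenanalysis of a matrix built from sums of squares. The same argument compares the orbit distance with the noncommutative Wasserstein distance.

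**Keywords:** Approximation algorithm; Eigenanalysis; Quiver representation; Robust orbit problem; Segmentation transformation; Simultaneous unitary equivalence.

## 1 Introduction

A family of matrices is often meaningful only up to a change of orthonormal basis. Examples include the autocovariances of a time series recorded in unknown coordinates, the operators describing a quantum device, and the maps in a representation of a quiver. Two noisy families are rarely equivalent, so one has to ask how far from equivalent they are. Let $G=\mathrm U(d_1)\times\cdots\times \mathrm U(d_q)$ be embedded block-diagonally in $\mathrm U(d)$, where $d=d_1+\cdots+d_q$. For complex $d\times d$ matrices $A_1,\dots,A_m$ and $B_1,\dots,B_m$, put

$$
\Delta=\min_{U\in G}\operatorname{err}(U),\qquad \operatorname{err}(U)^2=\sum_{k=1}^m\|UA_kU^*-B_k\|_{\rm F}^2 . \tag{1}
$$

This paper concerns the approximation of $\Delta$ within a multiplicative factor.

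Whether $\Delta=0$ can be decided in polynomial time by algebraic methods (Chistov et al., 1997), but those methods do not tolerate noise. Bürgisser et al. (2024) formulated the approximation of orbit distances as the *robust orbit problem*. They treated tori acting with arbitrary integer weights. There an almost polynomial factor is NP-hard, and their algorithm with an exponential factor runs in polynomial time under a version of the abc-conjecture. Noncommutative groups were left open.

For (1), the closest result is the unitary equivalence test of Allen-Zhu et al. (2018), which splits the space repeatedly at spectral gaps. Its error bound is a power of $\Delta$ whose exponent tends to zero as the input grows. This suffices for their exact application, but it gives no multiplicative guarantee. We know of no earlier polynomial-time algorithm with such a guarantee for general families.

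Our procedure resembles the segmentation method of Chang et al. (2024), which builds on Chang et al. (2018). To make a family of autocovariance functions block diagonal, they normalise it, add up the squares of its members so that nothing cancels, and read the transformation from the eigenvectors of the sum. Their theory requires different blocks to have separated spectra. We show that (1) is a segmentation problem in which this separation is absent. We form a sum of squares on the space of $d\times d$ matrices, take a short step along one eigenvector, renormalise, and repeat.

There are three contributions. Firstly, we solve the robust orbit problem for (1) within the factor $60d^3\sqrt{\log(2d)}$, deterministically and in time polynomial in the bit length of the input. No number-theoretic hypothesis is needed.

Secondly, we identify a potential on the unit ball of matrices that can always be lowered, by a radial move or along an eigenvector, when a good alignment exists. This avoids the accumulation of errors that comes with repeated splitting.

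Thirdly, we show that enlarging the space by an arbitrary tracial algebra reduces the distance by at most a polynomial factor in $d$.

We do not claim that the exponent 3 is optimal. Noncompact groups and tensor-product actions are not covered, and we report no numerical study.

Several special cases and ingredients are known. One Hermitian pair is handled by Hoffman and Wielandt (1953), and group synchronisation by Bandeira et al. (2013). Naor et al. (2014) approximate the maximum of a bilinear form in unitary matrices within a constant, which does not control a small distance. Related perturbation questions are studied by Cai and Li (2017), Xu et al. (2025) and Faisal et al. (2026). Sums of squared commutators were used for block diagonalisation by Maehara and Murota (2011). Our energy is a function of Kempf–Ness type (Kempf and Ness, 1979). The Möbius maps and the characteristic function in our main proof are classical (Sz.-Nagy and Foias, 1970). Their use here was suggested by the first-return interpretation of Grünbaum et al. (2013). Walking from the centre of a convex body towards an extreme point under a potential is an idea from discrepancy theory (Bansal et al., 2022; Pesenti and Vladu, 2023).

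Section 2 develops the procedure for a given tolerance. Section 3 selects the tolerance and treats real families. Section 4 states the guarantees, and the supplementary material contains all proofs.

*Notation.* We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_{\rm F}$ for the Frobenius norm and $\log$ for the natural logarithm. Let $\mathfrak M=M_{d_1}(\mathbb C)\oplus\cdots\oplus M_{d_q}(\mathbb C)$, so that $G$ is the unitary group of $\mathfrak M$. The polar factor of an invertible $X$ is $X(X^*X)^{-1/2}$. Put $\alpha_d=30d^3\sqrt{\log(2d)}$.

## 2 Segmentation of the joint family

### 2.1 Alignment as a linear decomposition

The case $q=1$ of (1) is simultaneous unitary conjugation. Taking $q=2$, with every matrix supported in one off-diagonal block, gives the left–right action. Taking one block for each vertex and one matrix for each arrow gives the action on representations of a quiver.

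Replacing each matrix by its Hermitian real and imaginary parts leaves $\operatorname{err}(U)$ unchanged. **We therefore assume that all $A_k$ and $B_k$ are Hermitian.** Define

$$
\partial_kY=B_kY-YA_k,\qquad \mathcal E(Y)=\sum_k\|\partial_kY\|_{\rm F}^2 ,
$$

so that $\mathcal E(U)=\operatorname{err}(U)^2$ for $U\in G$. Consider the joint family $D_k=A_k\oplus B_k$ and the unitary matrix

$$
\Gamma_U=\frac1{\sqrt2}\begin{pmatrix}I&-U^*\\ U&I\end{pmatrix}.
$$

The lower left block of $\Gamma_U^*D_k\Gamma_U$ is $\partial_kU/2$. Thus $U$ aligns the two families exactly when $\Gamma_U$ segments the joint family. In that case the two groups are unitarily equivalent, so the eigen-gap between them is zero.

**Example 1.** Three natural shortcuts fail.

(i) For the three Pauli matrices, $\sum_kA_k^2=3I$. Its eigenvectors carry no information.

(ii) Take $q=m=1$, $A_1=\operatorname{diag}(0,1)$ and $B_1=\operatorname{diag}(0,10)$. The least eigenvalue of the form $\mathcal E$ is zero and its eigenvector has rank one, whereas $\Delta=9$. A single eigenanalysis matches only part of the space.

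(iii) Take $q=d\ge5$ and $A_k=B_k=e_ke_{k+1}^*$ with indices modulo $d$, before passing to Hermitian parts. For $U=\operatorname{diag}(u_k)$ we have $\operatorname{err}(U)^2=\sum_k|u_k-u_{k+1}|^2$, so $\Delta=0$. By convexity of $-\cos$ near $2\pi/d$, the point $u_k=e^{2\pi{\rm i}k/d}$ is a local minimum with positive value. Descent on $G$ therefore has no multiplicative guarantee.

### 2.2 Normalisation and the sum of squares

We work in the ball $\mathbb D=\{X\in\mathfrak M:\|X\|<1\}$. For $X\in\mathbb D$, write $P=I-X^*X$ and $Q=I-XX^*$, and put

$$
T_X=\begin{pmatrix}P^{-1/2}&X^*Q^{-1/2}\\ XP^{-1/2}&Q^{-1/2}\end{pmatrix},\qquad
\phi_X(Y)=X+Q^{1/2}Y(I+X^*Y)^{-1}P^{1/2}. \tag{2}
$$

The map $\phi_X$ sends $\mathbb D$ onto itself and $0$ to $X$. By Lemma A1, the normalised joint family has the form

$$
T_X^{-1}D_kT_X=\begin{pmatrix}A_k^X&-F_k^*\\ F_k&B_k^X\end{pmatrix},\qquad F_k=Q^{-1/2}(\partial_kX)P^{-1/2}. \tag{3}
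$$

Write $\partial_k^XY=B_k^XY-YA_k^X$. We monitor three quantities:

$$
h(X)=\sum_k\|F_k\|_{\rm F}^2,\qquad b(X)=\operatorname{tr}P^{-1},\qquad \tau(X)=\operatorname{tr}P .
$$

The first is the off-diagonal mass in (3). The second is a barrier, and the third measures how far $X$ is from being unitary. Given a tolerance $\varepsilon>0$, set

$$
\eta=\frac1{\lceil2\log(2d)\rceil}\le\frac12,\qquad \kappa=5+2\eta,\qquad \mu=\frac{2\varepsilon^2}{\eta},
$$

and define the potential

$$
\Phi(X)=\log f(X)+\kappa\log\tau(X),\qquad f(X)=h(X)+\mu\, b(X). \tag{4}
$$

For $Y\in\mathfrak M$, introduce the sums of squares

$$
\begin{aligned}
w_h(Y)&=\sum_k\big\{\|\partial_k^XY\|_{\rm F}^2+\|F_k^*Y\|_{\rm F}^2+\|YF_k^*\|_{\rm F}^2\big\},\\
w_b(Y)&=\|YP^{-1/2}\|_{\rm F}^2+\|P^{-1/2}X^*Y\|_{\rm F}^2,\\
w_\tau(Y)&=\|Q^{1/2}YP^{1/2}\|_{\rm F}^2 .
\end{aligned}
$$

The eigenanalysis is applied to the Hermitian form

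$$
\mathcal H_X(Y)=\frac{w_h(Y)+\mu\, w_b(Y)}{f(X)}-\kappa\,\frac{w_\tau(Y)}{\tau(X)} \tag{5}
$$

on $\mathfrak M$, with respect to the Frobenius inner product. It is represented by a matrix of order at most $d^2$. At $X=0$ its eigenvectors are those of $\mathcal E$. At later points, $w_\tau$ favours the part of the space on which $X$ is not yet isometric. Let

$$
r(X)=\frac{{\rm d}}{{\rm d}t}\,\Phi\{\phi_X(tX)\}\Big|_{t=0}
$$

be the radial derivative of the potential.

**Proposition 1.** *Suppose $\varepsilon\ge\Delta$. For every $X\in\mathbb D$, either $r(X)\le-\eta/2$ or $\lambda_{\min}(\mathcal H_X)\le-\eta/(2d)$.*

To see why this holds, let $U$ be a good alignment. For each $|z|=1$, the matrix $\phi_{-X}(zU)$ is unitary and is a good alignment in the normalised coordinates. Subtracting its mean over $z$ leaves a direction concentrated where $X$ is not yet isometric. The procedure cannot compute this direction, but the eigenanalysis finds one that is at least as good.

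### 2.3 Alignment procedure

Put

$$
t_1=\frac{\eta}{1000},\qquad t_2=\Big(\frac{\eta}{3200d}\Big)^{1/2},\qquad \gamma=\frac{4\times10^{-5}\eta^2}{d^2}.
$$

**Algorithm 1** (alignment with tolerance $\varepsilon$).

(i) Start from $X=0$.

(ii) While $\tau(X)\ge1/2$, do the following.

- Compute an eigenvector $V$ of $\mathcal H_X$ for its least eigenvalue, with $\|V\|_{\rm F}=1$.
- Form the five candidates $\phi_X(t_1X)$ and $\phi_X(t_2\omega V)$, where $\omega\in\{\pm1,\pm{\rm i}\}$.
- If the best candidate lowers $\Phi$ by at least $\gamma$, replace $X$ by it. Otherwise stop and report failure.

(iii) Return the polar factor of $X$.

**Remark 1.** The procedure also applies to continuous families. Suppose that two $p$-variate functional time series have autocovariance functions $\Sigma_k(u,v)$ and $\Sigma_k'(u,v)$, and that we wish to minimise

$$
\sum_{k=0}^{k_0}\iint\|O\Sigma_k(u,v)O^{\top}-\Sigma_k'(u,v)\|_{\rm F}^2\,{\rm d}u\,{\rm d}v
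$$

over orthogonal $O$. The entries, viewed as functions of $(k,u,v)$, span a space of dimension at most $2p^2$. Expansion in an orthonormal basis of this space gives the real version of (1) with $m\le2p^2$.

## 3 Selection of the tolerance and real families

The distance $\Delta$ is unknown. We start from an upper bound and halve $\varepsilon$ until Algorithm 1 first fails. A failure proves that $\Delta>\varepsilon$, while the preceding run supplies a good alignment. For rational input, a nonzero $\Delta$ is at least exponentially small in a polynomial of the input length (Lemma A5). Hence polynomially many halvings suffice.

Now suppose that the original matrices are real. Let $\Delta_{\mathbb R}$ be the minimum in (1) over $\mathrm O(d_1)\times\cdots\times\mathrm O(d_q)$. Given a complex alignment $U$, choose $\theta$ so that $-e^{-2{\rm i}\theta}$ bisects a longest arc of the unit circle between consecutive eigenvalues of $U^{\top}U$. We return the polar factor of the real matrix

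$$
X_\theta=\tfrac12\big(e^{{\rm i}\theta}U+e^{-{\rm i}\theta}\overline U\big). \tag{6}
$$

## 4 Theoretical properties

No regularity condition is imposed on the two families.

**Theorem 1.** *For every $\varepsilon>0$, Algorithm 1 stops after $O\{d^2\log^3(2d)\}$ eigenanalyses. Moreover:*

*(i) if $\varepsilon\ge\Delta$, it does not fail;*

*(ii) whenever it does not fail, its output $U\in G$ satisfies $\operatorname{err}(U)\le\alpha_d\,\varepsilon$.*

Neither the number of iterations nor the factor depends on $m$, on $\varepsilon$, or on the norms of the matrices. The next theorem gives the corresponding result in the bit model.

**Theorem 2.** *Suppose that the entries of the two families have rational real and imaginary parts. There is a deterministic algorithm, polynomial in the bit length of the input, with the following behaviour. If $\Delta=0$, it reports this. Otherwise it returns a rational number $\widehat\Delta$ and an invertible rational matrix whose polar factor $U\in G$ satisfies*

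$$
\widehat\Delta<\Delta\le\operatorname{err}(U)\le 60d^3\sqrt{\log(2d)}\;\widehat\Delta .
$$

*For real families, the same holds with $\Delta_{\mathbb R}$, an orthogonal $U$, and the factor $60d^4\sqrt{\log(2d)}$.*

Some loss is unavoidable, at least in the real case. Given a graph on $d$ vertices, take $q=d$ and $A_{uv}=-B_{uv}=e_ue_v^{\top}$ for each edge $uv$. Then $\Delta_{\mathbb R}^2/4$ is the least number of edges left uncut by a bipartition. Approximating this number within any constant is Unique-Games-hard (Khot et al., 2007).

Our last result allows alignment in a larger space. Let $\mathcal N$ be a von Neumann algebra with a faithful normal tracial state ${\rm t}$. Equip $M_d(\mathbb C)\otimes\mathcal N$ with the norm $\|\cdot\|_2$ induced by $\operatorname{tr}\otimes\,{\rm t}$. Define

$$
\Delta_*^2=\inf\sum_k\|(B_k\otimes1)U-U(A_k\otimes1)\|_2^2 ,
$$

where the infimum is over all such $\mathcal N$ and all unitaries $U\in\mathfrak M\otimes\mathcal N$.

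**Theorem 3.** *We have $\Delta_*\le\Delta\le\alpha_d\,\Delta_*$.*

Taking $\mathcal N=M_N(\mathbb C)$ shows that if $N$ copies of one family can be matched with $N$ copies of the other with error $\varepsilon\sqrt N$, then single copies can be matched with error $\alpha_d\varepsilon$. This bound is uniform in $N$. For $q=1$, the quantity $d^{-1/2}\Delta_*$ is the Wasserstein distance of Biane and Voiculescu (2001) between the laws of the two families; see Gangbo et al. (2022) and Haagerup and Musat (2011). Theorems 2 and 3 therefore approximate that distance within a polynomial factor as well.

---

# Supplementary material

Section A states the auxiliary lemmas, Sections B–E prove the main results, and Section F proves the lemmas. Throughout, $S=X^*X$. The symbols $h,b,\tau,f$ without an argument are evaluated at $X$.

## A Auxiliary lemmas

**Lemma A1.** *Let $X\in\mathbb D$ and $Y\in\mathfrak M$ with $\|Y\|\le1$. Write*

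$$
Z=\phi_X(Y),\qquad N_R=P^{-1/2}(I+X^*Y),\qquad N_L=(I+YX^*)Q^{-1/2}.
$$

*Then (3) holds, $\phi_X(-X)=0$, $\phi_X\{\phi_{-X}(Y)\}=Y$, and*

$$
I-Y^*Y=N_R^*(I-Z^*Z)N_R,\qquad I-YY^*=N_L(I-ZZ^*)N_L^*, \tag{S.1}
$$

$$
N_L(\partial_kZ)N_R=R_k(Y):=F_k+\partial_k^XY+YF_k^*Y. \tag{S.2}
$$

*In particular,*

$$
\partial_k^XX=F_k+XF_k^*X. \tag{S.3}
$$

**Lemma A2.** *Let $X\in\mathbb D$ and $0<t\le1/2$.*

*(i) We have $r(X)=(r_h+\mu r_b)/f+\kappa r_\tau/\tau$, where*

$$
r_h=2h+2\operatorname{Re}\sum_k\operatorname{tr}(F_k^*XF_k^*X),\qquad r_b=2\operatorname{tr}(P^{-1}S),\qquad r_\tau=-2\operatorname{tr}(PS).
$$

*(ii) We have $\Phi\{\phi_X(tX)\}\le\Phi(X)+t\,r(X)+176t^2$.*

*(iii) If $V\in\mathfrak M$, $\|V\|_{\rm F}=1$ and $\mathcal H_X(V)\le0$, then*

$$
\min_{\omega^4=1}\Phi\{\phi_X(t\omega V)\}\le\Phi(X)+t^2\mathcal H_X(V)+704t^4 .
$$

*(iv) If $\|Y\|\le t$ and $Z=\phi_X(Y)$, then $I-Z^*Z\succeq\frac{1-t}{1+t}P$.*

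The next lemma is a form of the standard bound for polar factors; compare Li (1995).

**Lemma A3.** *If $X\in\mathfrak M$ has least singular value $\sigma>0$, then its polar factor $U\in G$ satisfies $\mathcal E(U)\le\sigma^{-2}\mathcal E(X)$.*

**Lemma A4.** *Suppose that the original families are real and $U\in G$. Then $X_\theta$ in (6) has least singular value at least $1/d$, and its polar factor $O$ satisfies $\operatorname{err}(O)\le d\operatorname{err}(U)$.*

**Lemma A5.** *Suppose that all $A_k,B_k$ have entries in $\mathbb Z[{\rm i}]$ and operator norm at most $M$, where $M\ge1$. Then either $\Delta=0$ or $\Delta\ge\delta_0:=(2d^{5/2}M^{2d^2})^{-1}$.*

## B Proof of Proposition 1

Choose $U\in G$ with $\mathcal E(U)\le\varepsilon^2$. For $|z|\le1$, put

$$
\Theta=\Theta_z=\phi_{-X}(zU),\qquad K=\Theta+X\in\mathfrak M .
$$

Let $\mathbb E$ denote the average over the circle $|z|=1$. Since $\|X\|<1$, the map $z\mapsto\Theta_z$ is holomorphic near the closed disc, and $\Theta_0=-X$. By (S.1), $\Theta_z$ is unitary on the circle. The mean value property gives

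$$
\mathbb EK=0,\qquad \mathbb E(K^*K)=P,\qquad \mathbb E(KK^*)=Q,\qquad \mathbb E(\Theta F_k^*\Theta)=XF_k^*X. \tag{S.4}
$$

We first bound $\partial_k^XK$. Apply (S.2) with $Y=\Theta$, for which $Z=zU$. This gives

$$
R_k(\Theta)=zN_L(\partial_kU)N_R .
$$

Here $\|N_R\|^2\le4\|P^{-1}\|\le4b$. Also, since $\mathbb E\Theta=-X$ and $\Theta^*\Theta=I$,

$$
\mathbb E(N_L^*N_L)=Q^{-1/2}\,\mathbb E\{(I+X\Theta^*)(I+\Theta X^*)\}\,Q^{-1/2}=Q^{-1/2}(I-XX^*)Q^{-1/2}=I .
$$

Consequently,

$$
\mathbb E\sum_k\|R_k(\Theta)\|_{\rm F}^2\le4b\,\mathcal E(U)\le4\varepsilon^2b. \tag{S.5}
$$

By the definition of $R_k$ and (S.3),

$$
\partial_k^XK=R_k(\Theta)-(\Theta F_k^*\Theta-XF_k^*X).
$$

By (S.4), the term in brackets is $\Theta F_k^*\Theta$ minus its mean. Its mean squared Frobenius norm is therefore at most $\mathbb E\|\Theta F_k^*\Theta\|_{\rm F}^2=\|F_k\|_{\rm F}^2$. Using $(x+y)^2\le(1+\eta)x^2+(1+\eta^{-1})y^2$ and (S.5), we obtain

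$$
\mathbb E\sum_k\|\partial_k^XK\|_{\rm F}^2\le(1+\eta)h+4(1+\eta^{-1})\varepsilon^2b=(1+\eta)h+2(1+\eta)\mu b. \tag{S.6}
$$

We next treat the other terms in $w_h$. By (S.4),

$$
\mathbb E\|F_k^*K\|_{\rm F}^2=\|F_k\|_{\rm F}^2-\|X^*F_k\|_{\rm F}^2,\qquad
\mathbb E\|KF_k^*\|_{\rm F}^2=\|F_k\|_{\rm F}^2-\|F_kX^*\|_{\rm F}^2 .
$$

The number $\operatorname{tr}(F_k^*XF_k^*X)$ equals both $\operatorname{tr}\{(F_k^*X)^2\}$ and $\operatorname{tr}\{(XF_k^*)^2\}$. The Cauchy–Schwarz inequality thus gives

$$
2\,|\operatorname{tr}(F_k^*XF_k^*X)|\le\|X^*F_k\|_{\rm F}^2+\|F_kX^*\|_{\rm F}^2 .
$$

Combining these facts with Lemma A2(i) and (S.6),

$$
r_h+\mathbb E\,w_h(K)\le(5+\eta)h+2(1+\eta)\mu b. \tag{S.7}
$$

For the barrier, (S.4) and $X^*QX=PS$ give $\mathbb E\,w_b(K)=\operatorname{tr}\{P^{-1}(P+PS)\}$. Since $P=I-S$,

$$
r_b+\mathbb E\,w_b(K)=\operatorname{tr}\{P^{-1}(2S+I-S^2)\}=\operatorname{tr}\{P^{-1}(2I-P^2)\}\le2b. \tag{S.8}
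$$

For the last term, $P\preceq I$ and (S.4) give

$$
\begin{aligned}
\mathbb E\,w_\tau(K)&=\mathbb E\operatorname{tr}(PK^*K)-\mathbb E\operatorname{tr}(PK^*XX^*K)\\
&\ge\operatorname{tr}P^2-\operatorname{tr}(XX^*Q)=\operatorname{tr}P^2-\operatorname{tr}(PS).
\end{aligned}
$$

Hence

$$
r_\tau-\mathbb E\,w_\tau(K)\le-\operatorname{tr}(PS)-\operatorname{tr}P^2=-\tau. \tag{S.9}
$$

As $4+2\eta\le5+\eta$, it follows from (S.7)–(S.9) that

$$
r(X)+\mathbb E\,\mathcal H_X(K)\le\frac{(5+\eta)h+(4+2\eta)\mu b}{f}-\kappa\le5+\eta-\kappa=-\eta. \tag{S.10}
$$

Suppose that $r(X)>-\eta/2$. Then $\mathbb E\,\mathcal H_X(K)<-\eta/2$. Since $\mathbb E\|K\|_{\rm F}^2=\tau\le d$, we conclude that $\lambda_{\min}(\mathcal H_X)\le-\eta/(2d)$. $\square$

## C Proof of Theorem 1

At the start, $h=0$ and $b=\tau=d$. Thus $\Phi(0)=\log(\mu d)+\kappa\log d$. We always have $f\ge\mu b\ge\mu d$. Whenever $\tau\ge1/2$, therefore,

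$$
\Phi(X)\ge\Phi(0)-6\log(2d).
$$

Each accepted step lowers $\Phi$ by at least $\gamma$. The loop is therefore entered at most $1+6\log(2d)/\gamma=O\{d^2\log^3(2d)\}$ times.

For part (i), apply Proposition 1. If $r(X)\le-\eta/2$, Lemma A2(ii) shows that the radial candidate lowers $\Phi$ by at least

$$
\frac{t_1\eta}{2}-176t_1^2=3.24\times10^{-4}\eta^2\ge1.4\gamma .
$$

Otherwise $\lambda_{\min}(\mathcal H_X)\le-\eta/(2d)$. Consider any $V$ with $\|V\|_{\rm F}=1$ and $\mathcal H_X(V)\le-0.4\eta/d$, which includes the eigenvector used by the algorithm. By Lemma A2(iii), one of the other four candidates lowers $\Phi$ by at least

$$
t_2^2\Big(\frac{0.4\eta}{d}-704t_2^2\Big)=\frac{0.18\,\eta^2}{3200\,d^2}\ge1.4\gamma. \tag{S.11}
$$

So the algorithm does not fail.

For part (ii), note that $t_1,t_2\le1/80$. By Lemma A2(iv), a step multiplies $\tau$ by at least $79/81$. Every iterate, including the last, thus has $\tau\ge0.48$. Since $\Phi(X)\le\Phi(0)$, $0.48^{-6}<82$ and $d^{2\eta}\le e$, every iterate satisfies

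$$
f(X)\le82\,\mu\,d^{6+2\eta}\le223\,\mu\,d^6. \tag{S.12}
$$

At termination $\tau<1/2$. Hence $\|P\|=\|Q\|<1/2$, and the least singular value of $X$ exceeds $2^{-1/2}$. By (3), $\mathcal E(X)\le\|P\|\,\|Q\|\,h\le f/4$. Lemma A3 and $\eta^{-1}\le4\log(2d)$ now give

$$
\operatorname{err}(U)^2\le2\,\mathcal E(X)\le\frac f2\le892\,d^6\log(2d)\,\varepsilon^2. \tag{S.13}
$$

Since $\sqrt{892}<29.9$, part (ii) follows. $\square$

## D Proof of Theorem 2

After clearing denominators, we may assume that the entries lie in $\mathbb Z[{\rm i}]$ and that the operator norms are at most $M\ge1$. Here $\log M$ is polynomial in the input length.

We first implement Algorithm 1 in finite precision. Put $\Lambda=2dmM\max(\varepsilon,\varepsilon^{-1})$. By (S.12), every iterate has $\|P^{-1}\|\le b\le223d^6$. By Lemma A2(iv), all iterates and candidates have norm at most $1-(500d^6)^{-1}$.

Consider the slightly larger convex set $\|X\|\le1-(1000d^6)^{-1}$. On this set, with $\|Y\|\le1/2$, the quantities (2)–(5) are obtained by sums, products, inverses, square roots and logarithms. Every matrix or scalar that is inverted, or whose square root or logarithm is taken, has norm and inverse norm at most $\Lambda^{O(1)}$. These quantities are therefore Lipschitz with constant $\Lambda^{O(1)}$. They can be evaluated to $L$ bits in time polynomial in $L$, $\log\Lambda$ and the input length. A unit vector whose Rayleigh quotient is within $0.1\eta/d$ of $\lambda_{\min}(\mathcal H_X)$ can also be found in polynomial time, and this accuracy suffices for (S.11).

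Round each candidate to $O(\log\Lambda)$ bits, so that $\Phi$ changes by at most $0.1\gamma$ and $\tau$ by at most $0.005$. Evaluate each decrease of $\Phi$ to within $0.1\gamma$, and accept a candidate when the computed decrease is at least $1.2\gamma$. Every accepted step then lowers $\Phi$ by at least $\gamma$ and keeps $\tau\ge0.48$. When $\varepsilon\ge\Delta$, the margin $1.4\gamma$ from Section C ensures that some candidate is accepted. Thus Theorem 1 holds for this implementation, and each run takes time polynomial in the input length and $|\log\varepsilon|$.

Now let $\varepsilon_0$ be the least power of two that is at least $2M\sqrt{md}$, so that $\varepsilon_0\ge\Delta$. Run the algorithm with $\varepsilon_j=2^{-j}\varepsilon_0$ for $j=0,1,\dots$. Stop at the first failure, or at a success with $\alpha_d\varepsilon_j<\delta_0$. Since $\log(1/\delta_0)=O\{d^2\log(2M)\}$, there are polynomially many runs.

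In the second case, Theorem 1(ii) and Lemma A5 give $\Delta=0$. In the first case $j\ge1$, and Theorem 1(i) gives $\Delta>\varepsilon_j$. The output $U$ of run $j-1$ satisfies $\operatorname{err}(U)\le2\alpha_d\varepsilon_j$. We return $\widehat\Delta=\varepsilon_j$ and the last iterate of that run.

For real families, Lemma A4 gives $\Delta\le\Delta_{\mathbb R}\le d\Delta$ and converts $U$ into the required orthogonal matrix. The angle $\theta$ and the matrix $X_\theta$ are needed only to $O(\log\Lambda)$ bits. The gap between $29.9$ and $30$ after (S.13) absorbs the resulting error. $\square$

## E Proof of Theorem 3

Taking $\mathcal N=\mathbb C$ gives $\Delta_*\le\Delta$. For the other inequality, let $\varepsilon>\Delta_*$. Choose $\mathcal N$ and a unitary $U\in\mathfrak M\otimes\mathcal N$ with error at most $\varepsilon$. Fix $X\in\mathbb D$, and identify every matrix with its tensor product with $1$.

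The proof of Lemma A1 is algebraic, so its identities hold for contractions $Y\in\mathfrak M\otimes\mathcal N$. Define $K=\phi_{-X}(zU)+X$ as before. The derivation of (S.4)–(S.10) uses only those identities, the mean value property, positivity and cyclicity of the trace, and the usual inequalities between operator and Hilbert–Schmidt norms. It therefore gives

$$
r(X)+\mathbb E\,\widetilde{\mathcal H}_X(K)\le-\eta,\qquad \mathbb E\|K\|_2^2=\tau\le d ,
$$

where $\widetilde{\mathcal H}_X$ is (5) with $\|\cdot\|_2$ in place of $\|\cdot\|_{\rm F}$.

For fixed $z$, write $K=\sum_aK_a\otimes n_a$ as a finite sum, with $K_a\in\mathfrak M$ and $n_a$ orthonormal in $L^2(\mathcal N,{\rm t})$. Each square in (5) is the squared norm of a linear map applied to the matrix factor. Hence

$$
\widetilde{\mathcal H}_X(K)=\sum_a\mathcal H_X(K_a)\ge\lambda_{\min}(\mathcal H_X)\,\|K\|_2^2 .
$$

The conclusion of Proposition 1 follows. Section C used the assumption $\varepsilon\ge\Delta$ only through that conclusion. Algorithm 1 therefore succeeds, and $\Delta\le\alpha_d\varepsilon$. Letting $\varepsilon\downarrow\Delta_*$ finishes the proof. $\square$

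## F Proofs of auxiliary lemmas

### F.1 Proof of Lemma A1

Let $J=I\oplus(-I)$ and $\widehat X=\begin{pmatrix}0&X^*\\X&0\end{pmatrix}$. Then $T_X=(I+\widehat X)(I-\widehat X^2)^{-1/2}$. It follows that $T_X$ is Hermitian and

$$
T_X^{-1}=T_{-X}=JT_XJ .
$$

In particular, $T_XJT_X=J$ and $T_X^{-1}JT_X^{-1}=J$.

Using $XP^{-1/2}=Q^{-1/2}X$ and $X+Y=X(I+X^*Y)+QY$, we obtain

$$
T_X\binom IY=\binom{P^{-1/2}(I+X^*Y)}{Q^{-1/2}(X+Y)}=\binom IZN_R. \tag{S.14}
$$

The block row $(-Y,\ I)T_X^{-1}$ has second block $N_L$ and annihilates (S.14). As $N_R$ is invertible,

$$
(-Y,\ I)\,T_X^{-1}=N_L\,(-Z,\ I). \tag{S.15}
$$

Evaluating the form $J$ on (S.14) and (S.15) gives (S.1). In particular, $\|Z\|\le1$. Equation (S.14) shows that $\phi_X(-X)=0$. Applying it first with $-X$ and then with $X$ shows that $\phi_X\{\phi_{-X}(Y)\}=Y$.

The matrix $JT_X^{-1}D_kT_X=T_XJD_kT_X$ is Hermitian. This gives the block form in (3), with $F_k$ defined as the lower left block. By (S.14) and (S.15),

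$$
N_L(\partial_kZ)N_R=N_L(-Z,\ I)\,D_k\binom IZN_R=(-Y,\ I)\,T_X^{-1}D_kT_X\binom IY=R_k(Y).
$$

Taking $Y=0$ gives the formula for $F_k$. Taking $Y=-X$, for which $Z=0$, gives (S.3). $\square$

### F.2 Proof of Lemma A2

For $\|Y\|<1$ and $Z=\phi_X(Y)$, equations (S.1) and (S.2) yield

$$
\begin{aligned}
h(Z)&=\sum_k\operatorname{tr}\{(I-YY^*)^{-1}R_k(Y)(I-Y^*Y)^{-1}R_k(Y)^*\},\\
b(Z)&=\operatorname{tr}\{P^{-1}(I+X^*Y)(I-Y^*Y)^{-1}(I+Y^*X)\},\\
I-Z^*Z&=P^{1/2}(I+Y^*X)^{-1}(I-Y^*Y)(I+X^*Y)^{-1}P^{1/2}.
\end{aligned} \tag{S.16}
$$

The last identity gives (iv), because its middle three factors multiply to a matrix that is at least $(1-t^2)(1+t)^{-2}I$.

Put $Y=\zeta V$ and expand (S.16) in powers of $\zeta$ and $\bar\zeta$. The terms of degree one in $h(Z)$, $b(Z)$ and $\tau(Z)$ are, respectively,

$$
2\operatorname{Re}\Big\{\zeta\sum_k\operatorname{tr}(F_k^*\partial_k^XV)\Big\},\qquad
2\operatorname{Re}\{\zeta\operatorname{tr}(P^{-1}X^*V)\},\qquad
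-2\operatorname{Re}\{\zeta\operatorname{tr}(PX^*V)\}.
$$

Taking $V=X$ and using (S.3) proves (i). The coefficients of $|\zeta|^2$ in the same three series are $w_h(V)$, $w_b(V)$ and $-w_\tau(V)$.

To bound the remainders, suppose that

$$
\|V\|\le1,\qquad \sum_k\|\partial_k^XV\|_{\rm F}^2\le6f. \tag{S.17}
$$

For $V=X$, this follows from (S.3), which bounds the sum by $4h$. For $V$ as in (iii), it follows from $w_h(V)\le\kappa f\,w_\tau(V)/\tau$, since $w_\tau(V)\le\tau\|V\|^2\le\tau$ and $\kappa\le6$.

Expand the inverses in (S.16) as geometric series. Use the Cauchy–Schwarz inequality for $h$, and $|\operatorname{tr}(CE)|\le\|E\|\operatorname{tr}C$ with $C\succeq0$ for $b$ and $\tau$. At $|\zeta|=1/2$, the sums of the absolute values of all terms in the three series are at most

$$
f\,\frac{(1+\sqrt6/2+1/4)^2}{(3/4)^2}<11f,\qquad
b\,\frac{(3/2)^2}{3/4}=3b,\qquad
\tau\,\frac{5/4}{(1/2)^2}=5\tau .
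$$

Define

$$
\ell(\zeta)=\Big\{\frac{f(Z)}f-1\Big\}+\kappa\Big\{\frac{\tau(Z)}\tau-1\Big\}.
$$

Since $\mu b\le f$ and $11+3+5\kappa\le44$, the terms of degree at least $j$ in $\ell$ contribute at most $44(2t)^j$ when $|\zeta|=t\le1/2$. Also $\Phi(Z)-\Phi(X)\le\ell(\zeta)$, because $\log x\le x-1$.

Taking $V=X$, $\zeta=t$ and $j=2$ proves (ii). For (iii), average $\ell(t\omega)$ over $\omega^4=1$. The only nonconstant monomial of degree at most three that survives is $|\zeta|^2$, and its coefficient is $\mathcal H_X(V)$. Taking $j=4$ proves (iii). $\square$

### F.3 Proof of Lemma A3

With the notation of Section F.1, $\widehat U=\operatorname{sign}(\widehat X)$. The eigenvalues $\lambda_i$ of $\widehat X$ satisfy $|\lambda_i|\ge\sigma$, so

$$
|\operatorname{sign}\lambda_i-\operatorname{sign}\lambda_j|\le\sigma^{-1}|\lambda_i-\lambda_j| .
$$

Comparing entries in an eigenbasis of $\widehat X$ gives $\|[D_k,\widehat U]\|_{\rm F}\le\sigma^{-1}\|[D_k,\widehat X]\|_{\rm F}$. Since $A_k$ and $B_k$ are Hermitian, $\|[D_k,\widehat X]\|_{\rm F}^2=2\|\partial_kX\|_{\rm F}^2$, and likewise for $U$. Summing over $k$ proves the lemma. $\square$

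### F.4 Proof of Lemma A4

The Hermitian real part of a real matrix has real entries, and its Hermitian imaginary part has purely imaginary entries. Hence $\mathcal E(\overline Y)=\mathcal E(Y)$, and the triangle inequality gives $\mathcal E(X_\theta)\le\mathcal E(U)$.

Next,

$$
X_\theta=\tfrac12e^{-{\rm i}\theta}\,\overline U\,(I+e^{2{\rm i}\theta}U^{\top}U).
$$

The matrix $U^{\top}U$ is unitary. By the choice of $\theta$, each of its eigenvalues is at angular distance at least $\pi/d$ from $-e^{-2{\rm i}\theta}$. The singular values of $X_\theta$ are therefore at least $\sin\{\pi/(2d)\}\ge1/d$. Its polar factor is real and block diagonal, and Lemma A3 gives the stated bound. $\square$

### F.5 Proof of Lemma A5

We use the theorem of Specht and Wiegmann (Wiegmann, 1961): two finite families of Hermitian matrices of the same order are simultaneously unitarily equivalent if and only if all corresponding words have equal traces.

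Adjoin the $q$ block projections $\Pi_1,\dots,\Pi_q$ to both families. A unitary equivalence between the enlarged families commutes with every $\Pi_j$, and so belongs to $G$. Thus, if $\Delta>0$, some word has different traces in the two enlarged families.

The spans of the words of length at most $l$ in the matrices $A_k\oplus B_k$ and $\Pi_j\oplus\Pi_j$ increase strictly with $l$ until they stabilise. They lie in a space of dimension $2d^2$. By linearity, some word of length $l\le2d^2$ has different traces. Both traces lie in $\mathbb Z[{\rm i}]$, so they differ by at least one in modulus.

Let $U$ attain $\Delta$, and replace the letters $UA_kU^*$ by $B_k$ one at a time. Each replacement changes the trace by at most $\sqrt d\,M^{l-1}\Delta$. Hence $1\le2d^{5/2}M^{2d^2}\Delta$. $\square$
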